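\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\IMM}{\operatorname{IMM}}
\newcommand{\Det}{\operatorname{det}}
\newcommand{\perm}{\operatorname{perm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

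\title[Formulas for determinants]{Formulas and shallow circuits for determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Det_n$ and $\perm_n$ be the determinant and the permanent of an $n\times n$ matrix of complex variables. Let $\IMM_{N,d}:=\tr(X_1\cdots X_d)$, where the $X_i$ are $N\times N$ matrices of distinct variables. A {\em formula} is a rooted binary tree with affine linear forms at its leaves and $+$ or $\times$ at its other vertices. Its size is the number of leaves. For a polynomial $f$, let $\underline L(f)$ (resp.\ $\underline h(f)$) be the least $s$ such that $f$ lies in the closure of the set of polynomials having a formula of size (resp.\ depth) at most $s$. Neither number increases under affine substitutions, and $\underline h(f)=\Theta(\log \underline L(f))$ by Brent's theorem [Br]. Throughout, logarithms are to base $2$, and $c,C$ denote positive absolute constants.

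Valiant [V] conjectured that $\perm_n$ is not a projection of a determinant of polynomial size. Mulmuley--Sohoni [MS] extended the conjecture to the orbit closure of the determinant, whose geometry was studied by Kumar [Ku]. In November 2026, Anthropic and OpenAI announced superpolynomial lower bounds for general circuits (cf.\ [O2] and the introduction of [R2]). Such bounds cannot apply to the determinant, which has small circuits. For it, the basic question is whether the estimates of Csanky [Cs] and Hyafil [Hy],
\[\underline L(\Det_n)\le n^{O(\log n)},\qquad \underline h(\Det_n)=O(\log^2 n),\]
can be improved. The classical lower bound for the formula size is Kalorkoti's $\Omega(n^3)$ [Ka]. Raz [R1] proved $n^{\Omega(\log n)}$ for multilinear formulas. Limaye--Srinivasan--Tavenas [LST] proved superpolynomial (at most quasipolynomial) bounds for circuits of constant depth.

A standard first step, taken in [LST], is to make the computation set-multilinear, so that it becomes a decomposition of a tensor. This costs a factor exponential in the degree $d$. Since $\IMM_{N,d}$ has formulas of size $N^{O(\log d)}$, the step is affordable only for $d\le(\log N)^{O(1)}$. A formula bound for $\Det_n$ obtained in this way from $\IMM_{N,d}$ is therefore at most $n^{O(\log\log n)}$.

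In this paper we avoid that step, and show that
\[\underline L(\Det_n)\ge n^{c\sqrt{\log n}},\qquad \underline h(\Det_n)\ge c(\log n)^{3/2}\]
(cf.\ Theorem \ref{det}). No restriction is placed on the formulas, and limits are allowed. This follows from the sharp estimate $\underline L(\IMM_{N,d})=N^{\Theta(\log d)}$ for all $2\le d\le 2^{\sqrt{\log N}}$ (cf.\ Theorem \ref{imm}). We also show that, for every $\Delta$, circuits of product-depth $\Delta$ which compute or approximate $\Det_n$ or $\perm_n$ have size at least
\[2^{n^{c/\Delta^2}}\]
(cf.\ Theorem \ref{shallow}). For fixed $\Delta$, the upper bound for $\Det_n$ is $2^{n^{O(1/\Delta)}}$. Our bound stays superpolynomial up to $\Delta=c\sqrt{\log n/\log\log n}$. In neither case do we reach the known upper bound for the determinant (cf.\ Remark \ref{limit}).

We use one deep result without proof: the existence of Euclidean prices for tensors, from the preprint [O1] of OpenAI. It is stated as Theorem \ref{price}. From it we construct, in Section 5, subadditive and submultiplicative measures on the whole polynomial ring. Each variable is given a {\em charge} in a Euclidean space, and a polynomial whose monomials have a common large charge has small measure. Charges are a vector-valued form of the weights of [LST]. The main point is that $\IMM_{N,d}$ does not have small measure (cf.\ Theorem \ref{main}).

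To prove this, we let a high power of the polynomial act on a product of exterior algebras, and estimate the price of the resulting tensor. Letting a polynomial act on an auxiliary algebra is the idea behind Koszul flattenings [LO] and shifted partial derivatives; the latter were used to bypass set-multilinearization in [AGKST]. Our estimate comes from the degenerations of determinants. In Section 3 we show that the prices of determinant forms define a valuation on a lattice. (The lattice is borrowed from the model theory of modules, cf.\ [P], and the valuation is modelled on the characters of Crawley-Boevey [CB].) In Section 4 we show that this lattice splits along every line, and deduce the estimate by the pigeonhole principle. Sections 6 and 7 contain the two applications.

\section{Weighted prices of tensors}

Let $E=\br^D$, with orthonormal basis $\epsilon_1,\dots,\epsilon_D$. A {\em placed tensor} is an element $T\in\bigotimes_{x\in S}V_x$, where $S\subset E$ is a finite set of {\em sites} and the $V_x$ are finite dimensional complex vector spaces. We may add sites with $V_x=\bc$ at will. Tensor products and direct sums are formed site by site. A {\em local map} is a tensor product of linear maps, one at each site. Put
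\[\delta(S):=\sqrt{2\pi}\;\mathbb{E}\max_{x\in S}\ip{G,x},\]
where $G$ is a standard Gaussian vector in $E$. Then $\delta(\{x,x'\})=|x-x'|$. If $S$ lies in the ball of radius $r$ about $0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{width}
\delta(S)\le 3r\min\bigl(\sqrt D,\sqrt{|S|}\bigr).
\end{equation}

We recall the following from [O1], in the form given in [R2, \S4.3]. Part (e) rests on [CHNVZ].

\begin{theorem}\label{price}
There is a function $H$ on placed tensors, with $H(0)=-\infty$ and $0\le H(T)<\infty$ for $T\neq0$, which has the following properties.
\begin{enumerate}
\item[(a)] $H$ is unchanged by isometries of $E$ and by adding trivial sites. It vanishes on nonzero tensors with one site.
\item[(b)] $H(T\otimes T')=H(T)+H(T')$.
\item[(c)] Local maps do not increase $H$.
\item[(d)] If $|S|\ge2$, then $2^{H/\delta(S)}$ is additive on direct sums of tensors placed in $S$.
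\item[(e)] In a fixed space $\bigotimes_xV_x$, each set $\{H\le t\}$ is Zariski closed.
\end{enumerate}
\end{theorem}

In particular, $2^{H/\delta(S)}$ is subadditive on ordinary sums, and a matrix of rank $r$ placed at $x,x'$ has price $|x-x'|\log r$.

From now on each $V_x$ is graded by $\br$, and we call the degrees {\em weights}. Write $T=\sum_{\lambda\in\br^S}T_\lambda$ accordingly, and let $|\lambda|:=\sum_x\lambda_x$. Define
\[H_1(T):=\max_\lambda\bigl(H(T_\lambda)+|\lambda|\bigr),\qquad \hH(T):=\sup_{n\ge1}\frac1nH_1(T^{\otimes n}).\]

\begin{lemma}\label{weighted}
{\rm(a)} $\hH$ is finite on nonzero tensors, invariant under isometries and additive on tensor products. Weight preserving local maps do not increase it, and the sets $\{\hH\le t\}$ are Zariski closed.

{\rm(b)} If $T=T_\lambda$, then $\hH(T)=H(T)+|\lambda|$. If $T$ has one site, then $\hH(T)$ is the largest weight occurring in $T$.

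{\rm(c)} For any positive $\delta\ge\delta(S)$, the function $2^{\hH/\delta}$ is subadditive on $\bigotimes_{x\in S}V_x$.

{\rm(d)} Decompose each $V_x$ into a direct sum of graded subspaces, and let $T_1,\dots,T_m$ be the resulting nonzero blocks of $T$. Then
\[\max_i\hH(T_i)\le\hH(T)\le\max_i\hH(T_i)+\delta(S)\log m.\]
\end{lemma}

\begin{proof}
We have $(T\otimes T')_\mu=\sum_\lambda T_\lambda\otimes T'_{\mu-\lambda}$, and each summand is a local projection of the sum. Hence
\[0\le H_1(T\otimes T')-H_1(T)-H_1(T')\le\delta(S)\log\#\{\lambda:T_\lambda\ne0\}.\]
So $H_1(T^{\otimes n})$ is superadditive in $n$. It is at most $n(H(T)+\max|\lambda|)$, so the supremum is a finite limit. The number of components of $T^{\otimes n}$ is polynomial in $n$, and additivity follows. The rest of (a), and (b), are immediate from Theorem \ref{price}.

For one site, (c) follows from (b). Otherwise $2^{H/\delta}$ is subadditive, since $t\mapsto t^{\delta(S)/\delta}$ is. Hence so is $2^{H_1/\delta}$. Expanding $(T+T')^{\otimes n}$ and using $H_1\le\hH$, we get
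\[2^{H_1((T+T')^{\otimes n})/\delta}\le\bigl(2^{\hH(T)/\delta}+2^{\hH(T')/\delta}\bigr)^n.\]
This proves (c). Part (d) follows from (a)--(c).
\end{proof}

\section{A lattice attached to determinants}

We regard a point $p=(x,w)\in E\times\br$ as a site $x$ together with a weight $w$. A {\em configuration} is a finite dimensional vector space $Y$ with linear maps $V_p\to Y$ whose images span $Y$. Here the $V_p$ are finite dimensional, and almost all of them are zero. Morphisms, direct sums and exact sequences are those of quiver representations. A quotient space of $Y$ is a configuration with the same $V_p$. We write $Y^n$ for the direct sum of $n$ copies.

Grade $V_x:=\bigoplus_wV_{(x,w)}$ by $w$. This grades the exterior algebra $\Lambda V_x$. We give weight $w$ to the functionals on its part of weight $w$. Order the set $S$ of sites, and define the nonzero placed tensor
\[\Det_Y\in\bigotimes_{x\in S}(\Lambda V_x)^*\]
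as the form sending $(\alpha_x)_{x\in S}$ to the component of $\bigwedge_x\alpha_x$ in $\Lambda^{\dim Y}Y\simeq\bc$. A {\em degree block} of $\Det_Y$ is obtained by fixing the exterior degree in each $V_p$.

\begin{lemma}\label{gamma}
The limit $\gamma(Y):=\lim_n\hH(\Det_{Y^n})/n$ exists, does not depend on the order of $S$, and is additive on direct sums. Moreover:
\begin{enumerate}
\item[(a)] $|\hH(\Det_{Y^n})-n\gamma(Y)|\le2|S|\delta(S)$ for all $n\geq 1$.
\item[(b)] Raising all the weights by $t$ raises $\gamma(Y)$ by $t\dim Y$.
\item[(c)] If $0\to Y'\to Y\to Y''\to0$ is exact, then $\gamma(Y)\ge\gamma(Y')+\gamma(Y'')$.
\item[(d)] Let $Y=\bc$, with one nonzero vector at $(x,w)$ and one at $(x',w')$, and let $l=|x-x'|$. Then $\gamma(Y)=l\log(2^{w/l}+2^{w'/l})$, read as $\max(w,w')$ if $l=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Lambda(V_x\oplus V'_x)$ with $\Lambda V_x\otimes\Lambda V'_x$, and fix the parities of the degrees in both factors at every site. On each of these $4^{|S|}$ blocks, $\Det_{Y\oplus Y'}$ and $\Det_Y\otimes\Det_{Y'}$ agree up to sign. By Lemma \ref{weighted},
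\[|\hH(\Det_{Y\oplus Y'})-\hH(\Det_Y)-\hH(\Det_{Y'})|\le2|S|\delta(S).\]
This gives the limit, its additivity and (a).

The form $\Det_{Y^n}$ has polynomially many degree blocks $T$. Hence
\begin{equation}\label{blocks}
\gamma(Y)=\lim_n\frac1n\max_T\bigl(H(T)+\text{total weight of }T\bigr).
\end{equation}
Reordering $S$ changes each $T$ only by a sign, so it does not change $\gamma$. Part (b) is also clear from \eqref{blocks}. In (d), for $l>0$, the blocks are matrices of rank $\binom ni$ and weight $iw+(n-i)w'$, so (d) follows from the binomial theorem. The case $l=0$ is clear.

For (c), choose splittings, so that the maps $V_p\to Y$ are block triangular. Multiply the off-diagonal blocks by $t\in\bc$. The resulting configuration is isomorphic to $Y$ for $t\ne0$, and is $Y'\oplus Y''$ for $t=0$. The determinant form of its $n$-th power is polynomial in $t$. Now use that the sets $\{\hH\le\text{const}\}$ are closed.
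\end{proof}

A {\em pointed configuration} is a pair $a=(Y,y)$ with $0\ne y\in Y$. Write $(Y,y)\le(Y',y')$ if some morphism $Y\to Y'$ sends $y$ to $y'$. This preorder has meets and joins:
\[a\wedge a'=\bigl(Y\oplus Y',(y,y')\bigr),\qquad a\vee a'=\bigl((Y\oplus Y')/\bc(y,-y'),(y,0)\bigr).\]
Define $\nu(Y,y):=\gamma(Y)-\gamma(Y/\bc y)$.

\begin{proposition}\label{valuation}
The function $\nu$ is monotone, and
\[\nu(a\vee a')+\nu(a\wedge a')=\nu(a)+\nu(a').\]
\end{proposition}

\begin{proof}
The quotients of $Y\oplus Y'$ by $(y,y')$ and by $(y,-y')$ are isomorphic. So the left side equals $\gamma(Y\oplus Y')-\gamma(Y/\bc y\oplus Y'/\bc y')$, which is the right side.

A morphism $\psi:(Y,y)\to(Y',y')$ gives a sequence of configurations
\[0\to Y\xrightarrow{(\psi,1)}Y'\oplus Y/\bc y\xrightarrow{(1,-\psi)}Y'/\bc y'\to0.\]
It is exact on the spaces $V_p$. It is exact on the ambient spaces since $\psi(y)\ne0$ and the dimensions add up. Lemma \ref{gamma}(c) now gives $\nu(Y,y)\le\nu(Y',y')$.
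\end{proof}

We recall some facts on lattices with a monotone valuation (cf.\ [Bi, Chap.\ X]). The function $\dist(a,a'):=\nu(a\vee a')-\nu(a\wedge a')$ is a pseudometric, and $\vee,\wedge$ are $1$-Lipschitz in each variable. Identify elements at distance zero and take the metric completion. The result is a modular lattice $\mathcal L$ on which $\nu$ is a strictly monotone valuation. We work in $\mathcal L$ from now on. A monotone family on which $\nu$ is bounded converges in $\mathcal L$.

For $p=(x,w)$, let $U(p)\in\mathcal L$ be the class of $(\bc,1)$ with one nonzero vector at $p$. Then $\nu(U(p))=w$. By Lemma \ref{gamma}(d), $U(x,w)$ increases with $w$, and $\dist(U(p),U(p'))=\|p-p'\|$, where
\begin{equation}\label{norm}
\|(x,w)\|:=2|x|\log\bigl(2^{w/(2|x|)}+2^{-w/(2|x|)}\bigr),\qquad\|(0,w)\|:=|w|.
\end{equation}
This function is even, positively homogeneous of degree one, and smooth where $x\neq0$.

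\begin{lemma}\label{between}
Let $q$ lie on the segment $[p,p']$. Put $a=U(p)$, $a'=U(p')$ and $b=U(q)$. Then
\[a\wedge a'\le b\le a\vee a',\qquad(a\vee b)\wedge(a'\vee b)=b=(a\wedge b)\vee(a'\wedge b).\]
In particular, $U(q)\le\bigvee_{p\in P}U(p)$ for every $q$ in the convex hull of a finite set $P$.
\end{lemma}

\begin{proof}
We have $\dist(a,a')=\dist(a,b)+\dist(b,a')$. Since $\dist(a,a')=2\nu(a\vee a')-\nu(a)-\nu(a')$, this says that
\[\nu(a\vee a')+\nu(b)=\nu(a\vee b)+\nu(a'\vee b)=\nu(a\vee a'\vee b)+\nu\bigl((a\vee b)\wedge(a'\vee b)\bigr).\]
Each term on the far right is at least the corresponding term on the far left, so both pairs are equal. This gives two of the four assertions. The other two follow on reversing the order and replacing $\nu$ by $-\nu$.
\end{proof}

\section{Splitting of the lattice along lines}

Fix a base point $o\in E\times\br$ and put $a=U(o)$. A {\em direction} is a vector $v=(x,w)$ with $x\ne0$. For $X\ge a\ge X'$, define
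\[\pi_vX:=\lim_{t\to\infty}X\wedge\bigl(a\vee U(o+tv)\bigr),\qquad\pi^vX':=\lim_{t\to\infty}X'\vee\bigl(a\wedge U(o+tv)\bigr).\]
By Lemma \ref{between} both families are monotone in $t$, so the limits exist. They depend only on the ray through $v$. For $X,X_1\ge a$, the definition and Lemma \ref{between} give
\begin{equation}\label{rules}
\pi_v(X\wedge X_1)=(\pi_vX)\wedge X_1,\quad\pi_vX\wedge\pi_{-v}X=a,\quad\pi_v\bigl(a\vee U(o-v)\bigr)=a.
\end{equation}
Thus $\pi_v\pi_{v'}X=\pi_vX\wedge\pi_{v'}X$, and the maps $\pi_v$ commute. Writing $|X|:=\nu(X)-\nu(a)$, we also get
\begin{equation}\label{half}
|\pi_vX|+|\pi_{-v}X|\le|X|.
\end{equation}
The dual statements hold for $\pi^v$. Let $\ell_v$ be the differential of $\|\cdot\|$ at $v$, so that $\ell_{-v}=-\ell_v$.

\begin{lemma}\label{split}
Let $q\in E\times\br$, $X=a\vee U(o+q)$ and $X'=a\wedge U(o+q)$. Then equality holds in \eqref{half} for $X$, and in its dual for $X'$. Moreover,
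\begin{equation}\label{defect}
\nu(X)-\nu(\pi_vX)+\nu(\pi^vX')-\nu(X')=\tfrac12\bigl(\|q\|-\ell_v(q)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For any $a_1,a_2,a_3\in\mathcal L$, we have $(a_1\vee a_2)\wedge a_3\ge(a_1\wedge a_3)\vee(a_2\wedge a_3)$. Applying $\nu$ gives
\begin{align*}
\nu(a_1\vee a_2\vee a_3)-\nu(a_1\wedge a_2\wedge a_3)&\le\sum_i\nu(a_i)-\sum_{i<j}\nu(a_i\wedge a_j)\\
&=\tfrac12\sum_{i<j}\dist(a_i,a_j).
\end{align*}
Take $a_1=a$, $a_2=U(o+tv)$ and $a_3=U(o+q)$. The left side of \eqref{defect} is the limit of
\[\nu(a_1\vee a_2\vee a_3)-\nu(a_1\vee a_2)+\nu(a_1\wedge a_2)-\nu(a_1\wedge a_2\wedge a_3),\]
and this is at most $\frac12(\|q\|+\|tv-q\|-\|tv\|)$. Letting $t\to\infty$ proves the inequality $\le$ in \eqref{defect}.

Add these inequalities for $v$ and $-v$. The right sides add up to $\|q\|$. By \eqref{half} and its dual, the left sides add up to at least $\nu(X)-\nu(X')=\|q\|$. So all the inequalities used are equalities.
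\end{proof}

\begin{corollary}\label{hom}
Let $\cm$ be the closed sublattice generated by the elements $a\vee U(p)$. Each $\pi_v$ is a lattice endomorphism of $\cm$, and $|\pi_vX|+|\pi_{-v}X|=|X|$ for all $X\in\cm$.

Dually, each $\pi^v$ is an endomorphism of the closed sublattice generated by the elements $a\wedge U(p)$.
\end{corollary}

\begin{proof}
Clearly $\pi_v\cm\subset\cm$. The map $\pi_v$ is monotone and preserves meets, so
\[|\pi_v(X\vee X_1)|+|\pi_v(X\wedge X_1)|\ge|\pi_vX|+|\pi_vX_1|,\]
with equality only if $\pi_v(X\vee X_1)=\pi_vX\vee\pi_vX_1$. Suppose that \eqref{half} is an equality for $X$ and $X_1$. Add the above inequalities for $v$ and $-v$, and compare with \eqref{half} for $X\vee X_1$ and $X\wedge X_1$. We get equality everywhere. So the elements for which \eqref{half} is an equality form a closed sublattice, on which $\pi_v$ preserves joins. By Lemma \ref{split}, it contains $\cm$.
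\end{proof}

{\em In the rest of the paper, $D,d\ge2$ and $Q$ are integers with}
\begin{equation}\label{param}
Q\ge D\log(2dD),
\end{equation}
{\em and we put $N:=2^{10Q}$, except where $N$ is explicitly quantified.} Let $\tau:=1/(4d)$ and $A:=\{\pm D\epsilon_1,\dots,\pm D\epsilon_D\}$. The convex hull of $A$ contains the unit ball.

\begin{proposition}\label{slope}
There is $\xi\in E$ with $|\xi|\ge Q$ such that the elements
\[J:=\bigvee_{x\in A}U(x,-\tau-\ip{\xi,x}),\qquad M:=\bigwedge_{x\in A}U(x,2\tau-\ip{\xi,x})\]
satisfy $\nu(J\vee M)-\nu(J)\ge2^{-5Q}$.
\end{proposition}

\begin{proof}
Let $o=(0,0)$, $o'=(0,\tau)$, $a=U(o)$ and $b=U(o')$. Then $a\le b$, $\nu(a)=0$ and $\nu(b)=\tau$. In this proof, $\pi_v$ is taken at the base point $o$, and $\pi^v$ at the base point $o'$.

Let $v=(x,w)$. Apply \eqref{defect} at $o$ with $q=(0,\tau)$, and at $o'$ with $q=(0,-\tau)$. Differentiating \eqref{norm}, we get
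\[\nu(\pi_vb)=\nu(\pi^va)=\tfrac12\bigl(\tau+\ell_v(0,\tau)\bigr)=\frac{\tau}{1+2^{-w/|x|}}.\]
By modularity, $\pi^va=\lim b\wedge(a\vee U(o'+tv))\ge\pi_vb$. Hence
\begin{equation}\label{same}
\pi^va=\pi_vb.
\end{equation}

We now choose $\xi$. Consider the finitely many directions $(\epsilon_j,-t)$, where $1\le j\le D$ and $t$ runs over the grid of spacing $2\tau/D=1/(2dD)$ in $[-2Q,2Q]$. To each choice of signs $\sigma(v)$ for these directions, assign the number $\nu\bigl((\prod_v\pi_{\sigma(v)v})b\bigr)/\tau$. By Corollary \ref{hom}, these numbers form a probability distribution, whose marginals are given by the same formula. The event $G_j(t)$ that $(\epsilon_j,-t)$ has sign $+$ has probability $1/(1+2^t)$.

Consider the event that $G_1(Q)$ holds, all the $G_j(-2Q)$ hold and all the $G_j(2Q)$ fail. Its probability is at least $2^{-Q-1}-2D\cdot2^{-2Q}\ge2^{-Q-2}$. On this event there are, for each $j$, consecutive grid points $\xi_j\pm\tau/D$ such that $G_j(\xi_j-\tau/D)$ holds and $G_j(\xi_j+\tau/D)$ fails, and we can take $\xi_1>Q$. By \eqref{param}, the number of possible vectors $\xi=(\xi_j)$ is at most
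\[(8QdD)^D=(2dD)^D(4D)^D(Q/D)^D\le2^{3Q}.\]
Fix $\xi$ with $\xi_1>Q$ for which these $2D$ conditions hold with probability at least $2^{-4Q-2}$. Put
\[v_x:=(x,\tau-\ip{\xi,x})\quad(x\in A),\qquad\Pi:=\prod_{x\in A}\pi_{v_x}.\]
The rays through the $v_x$ are those through $(\epsilon_j,-\xi_j+\tau/D)$ and $-(\epsilon_j,-\xi_j-\tau/D)$. Therefore
\[\nu(\Pi b)\ge\tau2^{-4Q-2}\ge2^{-5Q}.\]

Since $A=-A$, we have $J=\bigvee_xU(o-v_x)$ and $M=\bigwedge_xU(o'+v_x)$. Let
\[Z:=\bigvee_{x\in A}\pi_{-v_x}b,\qquad K:=a\vee J\vee Z\in\cm.\]
By \eqref{rules} and Corollary \ref{hom}, $\Pi K=a$. So $(\Pi b)\wedge K=\Pi(b\wedge K)=a$.

Dually, $\Pi':=\prod_x\pi^{-v_x}$ satisfies $\Pi'(b\wedge M)=b$. Also $\Pi'a=Z$ by \eqref{same}. Hence
\[b\le\Pi'\bigl(a\vee(b\wedge M)\bigr)=Z\vee(b\wedge M)\le K\vee M.\]
Since $J\le K$ and $\Pi b\le b$, we conclude that
\[\nu(J\vee M)-\nu(J)\ge\nu(K\vee M)-\nu(K)\ge\nu(K\vee\Pi b)-\nu(K)=\nu(\Pi b).\]
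This proves the proposition.
\end{proof}

\section{Lifts of iterated matrix multiplication}

Fix $\xi$ as in Proposition \ref{slope}. Let $V=\bc^N$, with basis $e_1,\dots,e_N$. At a site $x$, give $V$ the weight $-\ip{\xi,x}$ and $V^*$ the weight $\ip{\xi,x}$. For an ordered finite set $S\subset E$, let $\Det^+_S$ be the form sending $(\alpha_x)_{x\in S}$, with $\alpha_x\in\Lambda V$, to the top coefficient of $\bigwedge\alpha_x$. Define $\Det^-_S$ in the same way from $V^*$. For $0\le k\le N$, let $F_k$ be the form placed in $A$ given by
\[F_k\bigl((\alpha_x\otimes\beta_x)_{x\in A}\bigr):=\Bigl\langle\bigwedge_x\alpha_x,\bigwedge_x\beta_x\Bigr\rangle_{N-k},\qquad\alpha_x\in\Lambda V,\ \beta_x\in\Lambda V^*,\]
where the subscript means that we pair the components of degree $N-k$. Call a nonempty subset $B$ of the closed unit ball {\em admissible} if $|B|\le3^D$.

\begin{proposition}\label{edge}
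There is $k$ such that, for every admissible $B$,
\[\hH(F_k)>\hH(\Det^+_{B\cup A})+\hH(\Det^-_{B\cup A})-k/d.\]
\end{proposition}

\begin{proof}
By \eqref{width} and \eqref{param}, both $|B\cup A|$ and $\delta(B\cup A)$ are at most $2^Q$. Put
\[\gamma^\pm:=\nu\Bigl(\bigvee_{x\in A}U(x,\mp\ip{\xi,x})\Bigr).\]
This is the value of $\gamma$ on $\bc$ with one nonzero vector at each of the indicated points. By Lemma \ref{between}, it does not change when $A$ is replaced by $B\cup A$. So Lemma \ref{gamma}(a) gives
\begin{equation}\label{sea}
\hH(\Det^\pm_{B\cup A})\le N\gamma^\pm+2^{2Q+1}.
\end{equation}

The element $J\vee M$ is represented by $(Y,\mathbf1)$, where $Y=\bc^A$ and $\mathbf1=(1,\dots,1)$. For each $x\in A$, the vector $\mathbf1$ sits at $(x,-\tau-\ip{\xi,x})$, and the $x$-th basis vector sits at $(x,2\tau-\ip{\xi,x})$. Let $W$ be the sum of the weights of the basis vectors. Since $\nu(J)=\gamma^+-\tau$, Proposition \ref{slope} gives
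\begin{equation}\label{gain}
\gamma(Y)\ge\gamma(Y/\bc\mathbf1)+\gamma^+-\tau+2^{-5Q}.
\end{equation}

We compute the determinant form of $Y^N=V^A$. At $x$ it has two arguments $\alpha_x,\beta_x\in\Lambda V$. The first is mapped in diagonally, and the second into the $x$-th summand. Let $*\beta\in\Lambda V^*$ be the functional sending $\alpha$ to the top coefficient of $\alpha\wedge\beta$. The diagonal map $\Lambda V\to\Lambda(V^A)\simeq\bigotimes_x\Lambda V$ is the transpose of the multiplication of $\Lambda V^*$. Hence
\[\Det_{Y^N}\bigl((\alpha_x\otimes\beta_x)_x\bigr)=\pm\Bigl\langle\bigwedge_x\alpha_x,\bigwedge_x*\beta_x\Bigr\rangle,\]
where the sign depends only on the degrees of the arguments. So a degree block of $\Det_{Y^N}$ with $\sum\deg\alpha_x=N-k$ is locally isomorphic to a degree block of $F_k$. Its total weight is that of the latter plus $NW-3\tau(N-k)$.

If we take for $\bigwedge\alpha_x$ a volume element of $V$, the same identity computes the determinant form of $(Y/\bc\mathbf1)^N$. Its nonzero degree blocks are thus those of $\Det_A^-$, with $NW-2\tau N$ added to the total weight. This is true for every $N$, so \eqref{blocks} gives $\gamma(Y/\bc\mathbf1)=\gamma^-+W-2\tau$.

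The form $\Det_{Y^N}$ has at most $(N+1)^{4D}$ degree blocks, and $4D\log(N+1)\le2^{2Q}$. By Lemmas \ref{gamma}(a) and \ref{weighted}(d), some $k$ satisfies
\[\hH(F_k)+NW-3\tau(N-k)\ge N\gamma(Y)-2^{2Q+1}-2^{3Q}.\]
Together with \eqref{gain} and $N=2^{10Q}$, this gives
\[\hH(F_k)\ge N(\gamma^++\gamma^-)-3\tau k+2^{5Q}-2^{2Q+1}-2^{3Q}.\]
Since $3\tau<1/d$, the proposition follows from \eqref{sea}.
\end{proof}

Let $R$ be the polynomial ring in the entries $x^{(i)}_{jl}$ of the matrices $X_i$, $i\in\bz/d$. We write $R_k$ for its part of degree $k$, and $[g]_k$ for the component of $g$ in $R_k$. Fix unit vectors $u_i\in E$, $i\in\bz/d$. Give each entry of $X_i$ the {\em charge} $u_i-u_{i-1}$. The charge $\chi$ of a monomial is the sum of the charges of its variables, counted with multiplicity.

\begin{definition}
Let $B\subset E$ be finite and nonempty. At a site $z\in B$, grade $R$ by giving a monomial of charge $\chi$ the weight $|\xi|\ip{\chi,z}$. A {\em lift} of $g\in R$ is a tensor $P\in\bigotimes_{z\in B}R$ whose image under multiplication is $g$. It lies in a product of finite dimensional graded subspaces, so $\hH(P)$ is defined. Put
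\[\varphi_B(g):=\inf\{\hH(P):P\text{ is a lift of }g\}.\]
\end{definition}

Sums and products of lifts are lifts, and multiplication in $R$ preserves weights. So Lemma \ref{weighted} gives the following.

\begin{lemma}\label{phi}
{\rm(a)} $\varphi_B(gg')\le\varphi_B(g)+\varphi_B(g')$, and nonzero scalar factors do not change $\varphi_B$.

{\rm(b)} $2^{\varphi_B/\delta}$ is subadditive for any positive $\delta\ge\delta(B)$.

{\rm(c)} $\varphi_B\le\varphi_{B'}$ if $B'\subset B$.

{\rm(d)} Let $z\in B$ and $t\ge0$. If $\ip{\chi,z}\le-t$ for every monomial of $g$, then $\varphi_B(g)\le-Qt$.
\end{lemma}

\begin{theorem}\label{main}
For any unit vectors $u_i$ and any admissible $B$, the polynomial $\IMM_{N,d}$ is not in the Zariski closure of $\{g\in R_d:\varphi_B(g)<-1\}$.
\end{theorem}

\begin{proof}
Let $\ca:=\bigotimes_{i\in\bz/d}(\Lambda V\otimes\Lambda V^*)$ be the ordinary (unsigned) tensor product of $2d$ exterior algebras. Let $\int:\ca\to\bc$ be the product of the top coefficients. Send $x^{(i)}_{jl}$ to the product of $e_j^*$ in the factor $i-1$ and $e_l$ in the factor $i$. These elements commute: different matrices use different exterior algebras, and exchanging two entries of one matrix produces two signs. We get an algebra homomorphism $\rho:R\to\ca$, with
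\[\rho(\IMM_{N,d})=\omega^{\otimes d},\qquad\omega:=\sum_je_j\otimes e_j^*.\]

For each $i$, choose an orthogonal map of $E$ taking $\xi$ to $\xi_i:=|\xi|u_i$, and let $A_i$ be the image of $A$. Note that $A_i$ is disjoint from $B$. For $g\in R$, let $T(g)$ be the form
\[(\alpha_{i,x}\otimes\beta_{i,x})_{i\in\bz/d,\,x\in A_i}\longmapsto\int\rho(g)\cdot\bigotimes_i\Bigl(\bigwedge_{x\in A_i}\alpha_{i,x}\otimes\bigwedge_{x\in A_i}\beta_{i,x}\Bigr).\]
The argument indexed by $(i,x)$ is placed at $x$, with weights defined by $\xi_i$ in place of $\xi$. Similarly, let $\Omega$ be the tensor product over $i$ of the forms $\Det^+_{B\cup A_i}\otimes\Det^-_{B\cup A_i}$, with weights defined by $\xi_i$ and with $B$ first in the order.

Let $P$ be a lift of $g$. At a site $z\in B$, the space of $\Omega$ is $\ca^*$. In $\Omega$, the functionals on the part of $\ca$ containing $\rho(x^{(i)}_{jl})$ have weight $\ip{\xi_{i-1}-\xi_i,z}$. This is the negative of the weight of $x^{(i)}_{jl}$ in $P$, and likewise for all monomials. So the evaluation map $\ca^*\otimes R\to\bc$ preserves weights. Applying it at every $z\in B$ takes $\Omega\otimes P$ to $T(g)$. Hence $\hH(T(g))\le\hH(\Omega)+\varphi_B(g)$.

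Take $k$ from Proposition \ref{edge}. By Lemma \ref{phi}(a), and since $\varphi_B(1)\le 0$, the Zariski closed set
\[\{g\in R_d:\hH(T(g^k))\le\hH(\Omega)-k\}\]
contains every $g\in R_d$ with $\varphi_B(g)<-1$.

On the other hand, $\omega^k=k!\sum_{|I|=k}e_I\otimes e_I^*$. So $T(\IMM_{N,d}^{\,k})$ is $(k!)^d$ times a tensor product of $d$ isometric copies of $F_k$. Orthogonal maps preserve admissibility, so Proposition \ref{edge} applies to each copy. It gives $\hH(T(\IMM_{N,d}^{\,k}))>\hH(\Omega)-k$. This proves the theorem.
\end{proof}

In both applications the charges are chosen as follows. For related one dimensional choices, see [LST] and [BDS].

\begin{lemma}\label{charges}
Let $m=D-1$ and $\theta\in\frac1d\bz^m$. The unit vectors $u_i$ can be chosen so that, for every monomial of degree $k$, the first $m$ coordinates of its charge form a vector in $(k\theta+\bz^m)/\sqrt m$.
\end{lemma}

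\begin{proof}
Take for the first $m$ coordinates of $u_i$ the fractional parts of those of $i\theta$, divided by $\sqrt m$. Choose the last coordinate so that $|u_i|=1$.
\end{proof}

\section{Size and depth of formulas for $\Det$}

Let $\cp(h,k)$ be the set of components $[g]_k$ of polynomials $g\in R$ having a formula of depth at most $h$. The following is a form of Hyafil's decomposition [Hy].

\begin{lemma}\label{cut}
Let $k\ge2$. Every element of $\cp(h,k)$ is a sum indexed by the tuples of nonnegative integers $(r,k_0,k_1,k_2)$ with
\[r<h,\qquad k_0+k_1+k_2=k,\qquad k_0<k/3,\qquad k_1,k_2\le2k/3.\]
The summand of index $(r,k_0,k_1,k_2)$ is itself a sum of at most $2^r$ products $g_0g_1g_2$, with $g_0\in\cp(h,k_0)$, $g_1\in\cp(h-r,k_1)$ and $g_2\in\cp(h-r,k_2)$.
\end{lemma}

\begin{proof}
Expand the formula, choosing one input at each sum vertex and the constant or the linear part at each leaf. In a term of degree $k$, every vertex used acquires a degree. The vertices of degree $>2k/3$ form a path from the root, which ends at a product vertex $v$. Let $k_1,k_2$ be the degrees at the inputs of $v$.

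The terms with given $v,k_1,k_2$ add up to $[f_0]_{k_0}[f_1]_{k_1}[f_2]_{k_2}$. Here $f_1,f_2$ are computed at the inputs of $v$. The polynomial $f_0$ is computed by the formula in which $v$ is replaced by $1$, and the other input of each sum vertex above $v$ by $0$. At most $2^r$ vertices $v$ lie at distance $r$ from the root.
\end{proof}

\begin{theorem}\label{imm}
For all large $N$ and all $2\le d\le2^{\sqrt{\log N}}$,
\[\underline h(\IMM_{N,d})=\Theta(\log N\cdot\log d),\qquad\underline L(\IMM_{N,d})=N^{\Theta(\log d)}.\]
\end{theorem}

\begin{proof}
Multiplying the matrices along a balanced tree gives the upper bounds. For the lower bounds, we may decrease $N$ and $d$ by substituting zeros and identity matrices. So it suffices to take
\[d=2^t,\qquad D=72t+1,\qquad Q\ge Ct^2,\qquad N=2^{10Q},\]
where $t\ge1$ and $C$ is so large that \eqref{param} holds and $D\le\sqrt Q$. Let $h:=\lfloor Qt/1300\rfloor$. By Theorem \ref{main}, it is enough to choose the $u_i$ and an admissible $B$ such that $\varphi_B<-1$ on $\cp(h,d)$.

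\smallskip
{\em Choice of the charges.} Let $m=72t$, and take $\theta$ uniformly at random in $(\frac1d\bz/\bz)^m$. For $0<k<d$, each coordinate of $k\theta$ is uniform on a nontrivial subgroup of $\br/\bz$. So it is at distance at least $1/4$ from $0$ with probability at least $1/3$. By Hoeffding's inequality, the probability that fewer than $m/4$ coordinates have this property is at most $e^{-m/72}<1/d$. Hence some $\theta$ is good for all such $k$. By Lemma \ref{charges}, every monomial of degree $0<k<d$ then has $|\chi|\ge1/8$.

Let $B$ be a maximal $1$-separated subset of the unit sphere. Comparing volumes gives $|B|\le3^D$. For each of the above monomials, some $z\in B$ is within distance $1$ of $-\chi/|\chi|$, so that $\ip{\chi,z}\le-1/16$.

\smallskip
{\em Patterns.} A {\em pattern} is a labelled plane tree, obtained from a single vertex labelled $(h,d)$ by repeatedly {\em splitting} leaves. To split a leaf $v$ labelled $(h_v,k_v)$, with $k_v\ge2$, choose a tuple $(r_v,k_0,k_1,k_2)$ as in Lemma \ref{cut}. Attach children labelled $(h_v,k_0)$, $(h_v-r_v,k_1)$ and $(h_v-r_v,k_2)$, omitting the first if $k_0=0$. We call $k_v$ the degree of $v$. Splitting $v$ lowers the sum of $h_wk_w$ over the leaves $w$ by at least $\frac23r_vk_v$. Hence, in every pattern,
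\begin{equation}\label{budget}
\sum_{v\text{ inner}}r_vk_v\le\tfrac32hd.
\end{equation}

Attach to a leaf $v$ the set $\cp(h_v,k_v)$. Attach to an inner vertex $v$ the set of linear combinations of at most $2^{r_v}$ products, each having one factor from the set of each child. Let $\cc(\Gamma)$ be the set at the root of the pattern $\Gamma$. Fix a leaf of $\Gamma$, and apply Lemma \ref{cut} to every polynomial used at that leaf. By distributivity, each element of $\cc(\Gamma)$ is a sum of one element of $\cc(\Gamma')$ for each pattern $\Gamma'$ obtained by splitting that leaf.

Let $n_v$ be the number of leaves below $v$. Call a pattern with $n\ge2$ leaves {\em cheap} if
\[\sum_{v\text{ inner}}r_v\sqrt{n_v}\le nQ/96.\]

\smallskip
{\em Reduction to cheap patterns.} Expand $g\in\cp(h,d)$ in stages $j=1,\dots,t$. At stage $j$, split leaves of degree $>d_j:=d/2^j$ until none is left, and then set aside the summands whose pattern is cheap. We claim that every summand is eventually set aside.

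If not, there are nested patterns $\Gamma_1,\dots,\Gamma_t$, none of them cheap. The inner vertices of $\Gamma_j$ are its vertices of degree $>d_j$, and it has at least $2^j$ leaves. The subtree at an inner vertex $v$ has at most $3k_v/d_j-2$ inner vertices. This follows by induction, considering separately the cases of no, one, and several inner children; in the second case we use that a child has degree at most $2k_v/3$. So $n_v\le6k_v/d_j$ in $\Gamma_j$, and
\[\frac Q{96}<2^{-j}\sum_{k_v>d_j}r_v\sqrt{6k_v/d_j}=\frac{\sqrt6}d\sum_{k_v>d_j}r_vk_v\sqrt{d_j/k_v}.\]
Sum over $j$. For a fixed $v$, the factors $\sqrt{d_j/k_v}$ add up to less than $7/2$. So \eqref{budget} gives $Qt/96<13h$, contrary to the choice of $h$. This proves the claim.

\smallskip
{\em The estimate.} The leaves of a cheap pattern have degrees strictly between $0$ and $d$. Decompose each polynomial at a leaf by assigning to each of its monomials a point $z\in B$ with $\ip{\chi,z}\le-1/16$. This writes $g=\sum g_\Gamma$, where $\Gamma$ now runs over distinct cheap patterns with leaves marked by points of $B$.

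Let $B_v$ be the set of marks below $v$. By \eqref{width}, $\delta(B_v)\le3\sqrt{n_v}$. Apply Lemma \ref{phi} from the leaves upwards, using $\varphi_{B_v}$ at the vertex $v$. If $\Gamma$ has $n$ leaves, we get
\[\varphi_B(g_\Gamma)\le-nQ/16+3\sum_{v\text{ inner}}r_v\sqrt{n_v}\le-nQ/32.\]
Such a $\Gamma$ has fewer than $2n$ vertices. So there are at most $K^n$ of them, where $K:=(4(h+1)^2d\,3^D)^2$. Put $\delta:=3\sqrt D\ge\delta(B)$. Then $\delta\log(2K)=O(Q^{3/4})$, which is at most $Q/64$ if $C$ is large. Therefore
\[2^{\varphi_B(g)/\delta}\le\sum_{n\ge2}K^n2^{-nQ/(32\delta)}\le\sum_{n\ge2}2^{-n}2^{-nQ/(64\delta)}\le2^{-Q/(32\delta)}.\]
Thus $\varphi_B(g)\le-Q/32<-1$, and the theorem is proved.
\end{proof}

The polynomial $\IMM_{N,d}$ has a branching program with at most $dN^2$ vertices. By Valiant's construction [V], for every $n\ge dN^2$ it is obtained from $\Det_n$, and also from $\perm_n$, by an affine substitution. Taking $N=\lfloor n^{1/3}\rfloor$ and $d=\lfloor2^{\sqrt{\log N}}\rfloor$, we get the following.

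\begin{theorem}\label{det}
There is $c>0$ such that, for all large $n$,
\[\underline L(\Det_n)\ge n^{c\sqrt{\log n}},\qquad\underline h(\Det_n)\ge c(\log n)^{3/2}.\]
\end{theorem}

Products of $3\times3$ matrices are universal for formulas [BC]. In terms of their orbit closures, the theorem reads as follows.

\begin{corollary}
Let $n$ be large and $9m>n^2$, and regard $x_0^{m-n}\Det_n$ as a form in $9m$ variables, where $x_0$ is a new variable. If it lies in $\overline{\GL(9m)\cdot\IMM_{3,m}}$, then $m\ge n^{c\sqrt{\log n}}$.
\end{corollary}

\begin{proof}
Every point of the orbit has a formula of depth $O(\log m)$. Put $x_0=1$ and apply Theorem \ref{det}.
\end{proof}

\section{Shallow circuits for $\Det$ and $\perm$}

In this section a circuit has affine linear forms as inputs. Its gates are linear combinations and products, both of arbitrary fan-in. Its size is the number of wires. Its {\em product-depth} is the largest number of product gates on a path.

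Fix integers $\Delta\ge1$ and $b\ge2$, and put
\[m=4\Delta+2,\qquad D=m+1,\qquad d=b^m,\qquad Q=\lceil D\log(2dD)\rceil.\]
Choose the charges by Lemma \ref{charges}, with $\theta=(b^{-1},\dots,b^{-m})$. Let
\[B:=\{0,\pm\epsilon_1,\dots,\pm\epsilon_m\},\qquad\mu:=2^{\varphi_B/(3\sqrt D)}.\]
The set $B$ is admissible. By Lemma \ref{phi}, $\mu$ is subadditive, submultiplicative and unchanged by nonzero scalars. Also $\mu\le1$, since $0\in B$.

Let $0<k<d$, and let $b^{j-1}$ be the largest power of $b$ dividing $k$. Then $k/b^j$ is at distance at least $1/b$ from $\bz$. So to each monomial of degree $k$ we can assign a point $z\in B\setminus\{0\}$ with $\ip{\chi,z}\le-1/(b\sqrt D)$. Suppose that all the monomials of $g$ are assigned the same point. Since $Q\ge3D$, Lemma \ref{phi}(d) gives
\begin{equation}\label{power}
\mu([g^j]_k)\le2^{-j/b}\quad\text{for all }j,k\ge0.
\end{equation}

Say that a power series $g$ has {\em type} $(M,K)$ if $\mu([g]_k)\le M2^{-k/K}$ for $1\le k\le d$. Put $M_0:=(d+1)^{4m+2}$.

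\begin{lemma}\label{compose}
Let $g$ have zero constant term and type $(M,K)$, with $M,K\ge1$. Then, for any power series $\psi$ in one variable, $\psi(g)$ has type $(M_0,2bK\log(Md))$.
\end{lemma}

\begin{proof}
Put $k_0:=2K\log(Md)$ and $K':=bk_0$. If $k_0\ge d$, the assertion follows from $\mu\le1$. Otherwise, discard the terms of $g$ of degree $>d$, and write $g=\sum_{z\in B}g_z$. Here $g_0$ consists of the terms of degree $>k_0$. For $z\ne0$, $g_z$ consists of the remaining monomials which are assigned $z$. We claim that
\[\mu([g_z^j]_k)\le2^{-k/K'}\quad\text{for all }z\in B\text{ and }j,k\ge0.\]
For $z\ne0$ this follows from \eqref{power}, since $g_z^j$ has degree at most $jk_0$. For $z=0$, we have
\[\sum_k\mu([g_0]_k)\,2^{k/(2K)}\le dM2^{-k_0/(2K)}=1.\]
The sum on the left is submultiplicative as a function of $g_0$, and $K'\ge2K$. This proves the claim.

For $k\le d$, the component $[\psi(g)]_k$ is a linear combination of products $\prod_{z\in B}[g_z^{j_z}]_{l_z}$, with $\sum l_z=k$ and $0\le j_z,l_z\le d$. There are at most $(d+1)^{2|B|}=M_0$ of them, and each has $\mu\le2^{-k/K'}$.
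\end{proof}

\begin{theorem}\label{shallow}
There is $c>0$ such that the following holds for all large $n$ and all $\Delta\ge1$. If $\Det_n$ or $\perm_n$ is a limit of polynomials computed by circuits of product-depth at most $\Delta$ and size at most $s$, then
\[s\ge2^{n^{c/\Delta^2}}.\]
\end{theorem}

\begin{proof}
Put $M:=(s+1)^2M_0$ and $\kappa:=2b\log(Md)$. Consider a circuit of size at most $s$ in the variables of $R$. We claim that every gate of product-depth $j$ has type $(M,\kappa^{2j})$. This is clear for affine forms.

Let $f_1\cdots f_r$, with $r\le s$, be a product gate whose inputs have type $(M,K)$. By interpolation in $t$, it is a linear combination of $s+1$ products $\prod_i(t+f_i)$ in which every factor has a nonzero constant term. Up to a scalar, such a product is
\[\prod_i(1+g_i)=\exp\Bigl(\sum_i\ln(1+g_i)\Bigr),\]
where each $g_i$ has zero constant term and type $(M,K)$. (This use of power sums goes back to [SW].) By Lemma \ref{compose}, the inner sum has type $(sM_0,\kappa K)$, and its exponential has type $(M_0,\kappa^2K)$. So the product gate has type $((s+1)M_0,\kappa^2K)$. Any gate is a linear combination of an affine form and at most $s$ product gates, of no greater product-depth. The claim follows by induction.

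Suppose that $\kappa\le b^2$. Then the output $g$ of a circuit of product-depth at most $\Delta$ satisfies
\[\log\mu([g]_d)\le\log M-d/\kappa^{2\Delta}\le\log M-b^2\le\log M-\kappa<-1.\]
So $\varphi_B([g]_d)<-1$. By Theorem \ref{main}, $\IMM_{N,d}$ is not a limit of such $g$.

We have $dN^2\le b^{C_1\Delta^2}$ for an absolute constant $C_1$. Take $b:=\lfloor n^{1/(C_1\Delta^2)}\rfloor$ and $c:=1/(4C_1)$. Assume first that $b\ge(C\Delta)^3$, where $C$ is a large constant. Since $n\ge dN^2$, the hypothesis on $\Det_n$ or $\perm_n$ passes to $\IMM_{N,d}$. Hence $\kappa>b^2$, that is,
\[4\log(s+1)+2\log(M_0d)>b.\]
The second term is $O(\Delta^2\log b)$, which is at most $b/2$. So $\log(s+1)>b/8$, and
\[\log s\ge(b+1)^{1/4}\ge n^{c/\Delta^2}.\]

Assume finally that $b<(C\Delta)^3$. Considering the cases $\Delta\le\log n$ and $\Delta>\log n$, we see that $n^{c/\Delta^2}\le\log n$ for large $n$. The first partial derivatives of a polynomial computed with $s\geq 1$ wires span a space of dimension at most $s$, and this is a closed condition. So $s\ge n^2$, which suffices.
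\end{proof}

\begin{corollary}
Circuits of polynomial size which compute or approximate $\Det_n$ have product-depth at least $c\sqrt{\log n/\log\log n}$.
\end{corollary}

\begin{remark}\label{limit}
Both gaps to the known upper bounds come from the condition $\log N\ge10D\log(2dD)$. It arises in Proposition \ref{slope}, where each of the $D$ coordinates of $\xi$ is fixed to within about $1/(dD)$. Section 6 uses $D$ of order $\log d$, and this section uses $D$ of order $\Delta$. We do not know whether Theorem \ref{main} has an analogue with $\log N$ of order $D+\log d$. The bound $\underline L(\Det_n)=n^{\Omega(\log n)}$ is not proved here.
\end{remark}

\end{document}
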